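# The Landau–Selberg–Delange method at the square-root barrier, and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Generalized Riemann Hypothesis, we evaluate sums of Landau–Selberg–Delange type over every interval and every reduced progression whose number of terms exceeds $\sqrt x$ by an explicit power of $\log x$. We extend Cramér's theorem on primes in short intervals to integers with exactly $k$ prime factors, uniformly for $k\ll\log\log x$. The length required is $\sqrt x$ divided by the density of integers with $(k+1)/2$ prime factors. We also treat Landau's theorems, the divisor functions and the Möbius function. The last of these cancels in all intervals of length $\sqrt x(\log x)^{(1-\log2)/2+\epsilon}$, which are shorter than Cramér's. We show that this exponent is the exact threshold for a logarithmic saving that survives perturbations which are small on the critical line.

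## 1. Introduction

The Landau–Selberg–Delange (LSD) method estimates $\sum_{n\le x}f(n)$ when the Dirichlet series of $f$ resembles a complex power of $\zeta(s)$; see [22, Chapters II.5–6]. Singha Roy [19] extended it to products of complex powers of Dirichlet $L$-functions, in order to let the modulus grow with $x$. His ranges are limited by the classical zero-free region and by a possible Siegel zero. A proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions (GRH) has since been announced by Alpöge; see Liu [9] for a written account. We keep GRH as an explicit hypothesis.

Under GRH, such sums are easily evaluated over any progression with $x^{1/2+\epsilon}$ terms. The question of uniformity therefore moves to the square-root barrier. For primes, Cramér's argument [3] works in intervals of length $h$ once $h/(\sqrt x\log x)\to\infty$. Much less was known for other sequences.

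Ramachandra's method [15] gives $h\ge x^{1/2+\epsilon}$ under the Riemann Hypothesis (RH); for unconditional results see [4, 12]. For the Möbius function, the range under RH recorded in [23] is $h\ge\sqrt x\exp((\log x)^{1/2+\epsilon})$, which follows from Soundararajan [20]. Harper [8] conjectured an estimate that would cross the barrier. Wang and Xu [23] obtained its analogue for the Liouville function and prime moduli by assuming the Ratios Conjecture as well as GRH.

Three difficulties arise when only GRH is available.

(i) Zeros may cluster, and sharp bounds for negative moments of $L$-functions very near the critical line are not known.

(ii) Even the conjectured moments lose too much, because they are dominated by integers with an atypical number of prime factors.

(iii) A local law in Cramér's range cannot afford to lose any power of $\log\log x$.

We address these difficulties by a general estimate (Proposition 3.1). As applications, we obtain:

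- the Sathe–Selberg theorem in intervals and progressions, with Cramér's range as the case $k=1$;
- Landau's theorems in intervals shorter than Cramér's;
- cancellation of the Möbius function, with an exponent that is optimal in the sense of §1.5.

The main idea is to discard, by a sieve bound, the integers with many large prime factors. The large primes then enter through a polynomial of low degree in a prime sum, instead of through its exponential. That sum is controlled by the number of nearby zeros, so no negative moment occurs. The small primes are handled by a first moment, after weighting towards typical integers.

Several ingredients have precedents. Bounding the effect of zeros by short prime sums goes back to Selberg, and underlies the moment bounds of Soundararajan and Harper [7]. Truncated exponentials are used by Radziwiłł and Soundararajan [14]. Our first moment bound is akin to the pseudomoment bounds of Bondarenko, Heap and Seip [1]. Restriction to the typical number of prime factors appears, in problems with an average over shifts or intervals, in work of Matomäki, Radziwiłł and Tao [11], Mangerel [10] and Sun [21]. Our sieve argument uses the splitting method of Erdős and Shiu [18].

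### 1.1. The main results: General statements

Fix an integer $A\ge2$, and let $\tau_A$ be the $A$-fold divisor function. A multiplicative function $f$ has **property $\mathcal P(A,D)$** if $|f|\le\tau_A$ and
$$f(p)=\sum_{\psi\bmod D}\alpha_\psi\psi(p)\quad(p\nmid D),\qquad\text{where }\sum_\psi|\alpha_\psi|\le A.$$
Its Dirichlet series then resembles $\prod_\psi L(s,\psi)^{\alpha_\psi}$. For fixed $D$, this is essentially the class considered in [5, 12].

Throughout, $x$ is large, $D\le x^A$, $q\le x$, $(a,q)=1$, $d=(q,D)$ and $0<h\le h'\le x$. We compare a short sum with a long one by writing
$$\Delta_f(h,h')=\sum_{\substack{x<n\le x+h\\ n\equiv a\ (q)}}f(n)-\frac{h\,\varphi(d)}{h'\varphi(q)}\sum_{\substack{x<n\le x+h',\ (n,q)=1\\ n\equiv a\ (d)}}f(n).$$
For fixed $D$, the second sum is within reach of the classical method. Let $\sum'$ denote a sum over primes not dividing $q$. Put $Q(v)=v\log v-v+1\ge0$, with $Q(0)=1$, and
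$$\mathcal M=\frac1{\log x}\exp\Big({\sum_{p\le x}}'\frac{|f(p)|}p\Big),\qquad \Theta={\sum_{p\le x}}'\frac{Q(|f(p)|/2)}p.$$
The sieve bound for either term of $\Delta_f$ is $O(h\mathcal M/\varphi(q))$.

**Theorem 1.1.** *Assume GRH, and let $f$ have property $\mathcal P(A,D)$. There is $c=c(A)>0$ such that, if $1\le W\le\log\log x$ and $h/q\ge\sqrt x\,e^{\Theta+W}$, then*
$$\Delta_f(h,x)\ll_A\frac{h\mathcal M}{\varphi(q)}\exp\Big(-\frac{cW^2}{\Theta+W}\Big).$$

With more terms in the progression, we can save any power of $\log x$.

**Theorem 1.2.** *Assume GRH, let $f$ have property $\mathcal P(A,D)$, and fix $\epsilon,K>0$. If $h/q\ge\sqrt x$ and $h'=\max\{h,x^{9/10}\}$, then*
$$\Delta_f(h,h')\ll_{A,\epsilon,K}\sqrt x\,(\log x)^\epsilon\exp\Big({\sum_{p\le x}}'\frac{|f(p)|^2}{4p}\Big)+\frac h{q(\log x)^K}.$$

Both theorems are uniform in $D$. In particular they cover the functions $z^{\omega_b(n)}$ studied in [19], where $z$ is bounded and $\omega_b(n)$ counts the prime factors of $n$ in the class $b\bmod D$.

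### 1.2. The Sathe–Selberg theorem in Cramér's range

Put
$$L_q={\sum_{p\le x}}'\frac1p,\qquad\delta(k)=\frac{L_q^{\,k-1}}{\Gamma(k)\log x}\qquad(k\ge1\text{ real}).$$
For integers $k\ll\log\log x$, this is the order of the density of those $n\asymp x$ that are coprime to $q$ and have $\omega(n)=k$.

**Theorem 1.3.** *Assume GRH. Let $k$ be an integer with $1\le k\le A\log\log x$, let $1\le R\le\log x$, and suppose that*
$$\frac h{\varphi(q)}\ge\frac{R\sqrt x}{\delta((k+1)/2)}.$$
*Then*
$$\sum_{\substack{x<n\le x+h,\ n\equiv a\ (q)\\ \omega(n)=k}}1=\big(1+O_A(R^{-1/200})\big)\frac h{x\varphi(q)}\sum_{\substack{x<n\le2x,\ (n,q)=1\\ \omega(n)=k}}1,$$
*and the last sum is $\gg_A x\,\delta(k)$.*

For $q=1$, the Sathe–Selberg formula thus holds as soon as $h/h_0\to\infty$, where $h_0$ is as follows.

| $k$ | $h_0$ |
|---|---|
| $1$ | $\sqrt x\log x$ (Cramér) |
| fixed | $\sqrt x\log x/(\log\log x)^{(k-1)/2}$ |
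| $(z+o(1))\log\log x$ | $\sqrt x(\log x)^{Q(z/2)+o(1)}$ |
| $2\log\log x+O(1)$ | $\sqrt{x\log\log x}$ |

### 1.3. Landau's theorems and the divisor functions

**Corollary 1.4.** *Assume GRH and fix $\epsilon>0$. In each of the following cases,*
$$\frac1h\sum_{x<n\le x+h}f(n)\sim\frac1x\sum_{n\le x}f(n)\qquad\text{for }\sqrt x(\log x)^{\kappa+\epsilon}\le h\le x.$$

1. *$f$ is the indicator of the sums of two squares, and $\kappa=(3-\log2)/4=0.5767\ldots$*
2. *$f$ is the indicator of the integers whose prime factors all lie in a fixed set of reduced classes of density $\beta>0$, and $\kappa=1-\beta(1+\log2)/2$.*
3. *$f=\tau_z$ for fixed real $z>0$, and $\kappa=Q(z/2)$.*

### 1.4. The Möbius and Liouville functions

Put $\theta=Q(1/2)=(1-\log2)/2=0.1534\ldots$

**Corollary 1.5.** *Assume GRH, fix $\epsilon,K>0$, and let $N=h/q\ge\sqrt x$. The sums below run over $x<n\le x+h$ with $n\equiv a\pmod q$.*

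1. *If $N\ge\sqrt x(\log x)^{\theta+\epsilon}$, then $\sum\mu(n)\ll N(\log x)^{-c}$ for some $c=c(\epsilon)>0$.*
2. *We have $\sum\mu(n)\ll\sqrt x(\log x)^{1/4+\epsilon}+N(\log x)^{-K}$.*
3. *If $N/\sqrt x\to\infty$, however slowly, then $\sum\lambda(n)\tau_2(n)=o(N\log x)$.*

*Parts 1 and 2 also hold for the Liouville function $\lambda$.*

### 1.5. Optimality of the exponent

Fix $\kappa\ge0$ and let $h=\sqrt x(\log x)^\kappa$. Consider functions $e_x$ on the primes, indexed by an unbounded set of $x$, with values in $[-1,1]$ and support in $[x^{299/300},x^2]$. We call $(e_x)$ a **small perturbation** if, for every fixed $k\ge1$,
$$\frac1T\int_{-T}^T\Big|\sum_p\frac{e_x(p)}{p^{1/2+it}}\Big|^k\,dt\longrightarrow0\qquad\text{uniformly for }x/h\le T\le x^{2/3}.$$
Let $\lambda_x$ be the completely multiplicative function with $\lambda_x(p)=-1+e_x(p)$.

**Theorem 1.6.** *Assume RH.*

1. *If $\kappa>\theta$, then every small perturbation satisfies $\sum_{x<n\le x+h}\lambda_x(n)\ll h(\log x)^{-c}$, where $c=c(\kappa)>0$.*
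2. *If $\kappa<\theta$, then some small perturbation satisfies $|\sum_{x<n\le x+h}\lambda_x(n)|\ge h(\log\log x)^{-4}$.*

The function $\lambda$ itself is expected to cancel in far shorter intervals, and we prove no cancellation below $\sqrt x$. Theorem 1.6 shows that lowering $\theta$ in Corollary 1.5(1) requires information that small perturbations do not preserve.

### Notation and conventions

We write $P^+(n)$ and $P^-(n)$ for the largest and least prime factors of $n$. The $v$-smooth part of $n$ is its largest divisor $m$ with $P^+(m)\le v$.

In §§2–3, $B\ge A$ is a fixed integer. Implied constants and the constant $C$, which may change from line to line, may depend on $B$. We fix a sufficiently large $u_0=u_0(B)$ and use the parameters
$$u_0\le u\le(\log\log x)^2,\qquad y=x^{1/u},\qquad J=20\lfloor u/\log u\rfloor\le u/40,\qquad M=x^{1/100}.$$
The function $\Phi(m)$ equals $1$ for $m\le\sqrt M$, vanishes for $m\ge M$, and is linear in $\log m$ in between.

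## 2. Key analytic inputs: Small primes, large primes, and zeros

For $T\ge1$ with $qT\ge x^{1/3}$, define
$$\mathbb E_T\,Y=\frac1{2T\varphi(q)}\sum_{\chi\bmod q}\int_{-T}^TY(\tfrac12+it,\chi)\,dt.$$
The hybrid mean value theorem [13, Theorem 6.4] gives
$$\mathbb E_T\Big|\sum_{n\le x^{1/3}}\frac{c_n\chi(n)}{n^s}\Big|^2\ll\sum_{(n,q)=1}\frac{|c_n|^2}n.\tag{2.1}$$

### 2.1. A first moment for the small primes

For multiplicative $b$ with $|b|\le\tau_B$, put
$$S_b(s,\chi)=\sum_m\frac{b(m)\Phi(m)\chi(m)}{m^s},\qquad\mathcal V(b)=\exp\Big({\sum_{p\le M}}'\frac{|b(p)|^2}{4p}\Big).$$

**Lemma 2.1.** *We have $\mathbb E_T|S_b|\ll\mathcal V(b)$. Moreover, let $j\ge1$ and $Z=\sum_{p\le x^{1/(20j)}}z_p\chi(p)p^{-s}$ with $|z_p|\le B$. Then, uniformly in $j$,*
$$\mathbb E_T|S_b||Z|^j\ll j!\,\mathcal V(b)\exp\Big(B\sum_p\frac{|z_p|}p\Big).$$

*Proof.* For $|X|\le1/(4B)$, the series $\sum_lb(p^l)X^l$ lies within $1/3$ of $1$. It therefore has an analytic square root $\sum_lg(p^l)X^l$, with $g(1)=1$, $g(p)=b(p)/2$ and $|g(p^l)|\le2(4B)^l$. Use these values to define a multiplicative function $g$ supported on the integers composed of primes in $(32B^2,M]$.

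Let $G=\sum_{m\le M}g(m)\chi(m)m^{-s}$. Let $G_0$ be the product of the Euler factors of $b\chi$ at the primes $p\le32B^2$; it is bounded on the critical line. The coefficients of $G_0G^2$ equal $b(m)\chi(m)$ for $m\le M$.

The Fourier transform of a trapezoid is integrable, so $\Phi(m)=\int m^{-i\tau}\,d\nu(\tau)$ for a measure $\nu$ of total variation $O(1)$. Hence
$$S_b(s,\chi)=\int(G_0G^2)(s+i\tau,\chi)\,d\nu(\tau).$$

For any $\tau$, the polynomial $G(s+i\tau,\chi)Z(s,\chi)^j/j!$ has length at most $x^{1/3}$. Its coefficients are dominated in modulus by the multiplicative function with Euler factors $e^{|z_p|X}\sum_l|g(p^l)|X^l$. So (2.1) gives
$$\mathbb E_T|G(s+i\tau,\chi)Z^j|^2\ll j!^2\exp\Big({\sum_p}'\frac{(|g(p)|+|z_p|)^2}p\Big)\le j!^2\,\mathcal V(b)\exp\Big(2B\sum_p\frac{|z_p|}p\Big).$$
Likewise $\mathbb E_T|G(s+i\tau,\chi)|^2\ll\mathcal V(b)$. This proves the first assertion, and the Cauchy–Schwarz inequality gives the second. ∎

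### 2.2. The large primes

Let $f$ have property $\mathcal P(B,D)$. Let $U(w)$ equal $1$ for $w\le2\log x$, vanish for $w\ge3\log x$, and be linear in between. Put
$$P(s,\chi)=\sum_{p>y}\frac{f(p)\chi(p)U(\log p)}{p^s},\qquad\beta_\chi=\sum_{\psi:\ \chi\psi\text{ principal}}\alpha_\psi.$$
Then $\sum_\chi|\beta_\chi|\le B$, and $\beta_\chi=0$ unless the conductor of $\chi$ divides $d$.

Given $1\le j\le J$, set $\ell=(\log x)/(40j)$, so that $e^\ell\ge y$. Let $V(w)$ vanish for $w\le\ell$, equal $U(w)$ for $w\ge2\ell$, and be linear in between. Define
$$P_0(s,\chi)=\beta_\chi\int_1^\infty\frac{V(\log v)}{\log v}\,v^{-s}\,dv,\qquad P_1=P-P_0.$$
This decomposition depends on $j$.

**Lemma 2.2.** *Assume GRH. Uniformly for $1\le j\le J$,*
$$\mathbb E_T|S_b||P_1|^j\ll j!\,(C\log u)^j\,u^C\,T^{j/\log x}\,\mathcal V(b).$$

*Proof.* Let $\chi^*\bmod r$ be the primitive character inducing $\chi\psi$, so that $r\le x^{B+1}$. Let $H$ be continuous, piecewise smooth and compactly supported, and put $\widehat H(\tau)=\int H(w)e^{i\tau w}\,dw$. Under GRH, Weil's explicit formula [6, Theorem 12.13] reads
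$$\sum_\gamma\widehat H(\gamma)+\sum_n\frac{\Lambda(n)}{\sqrt n}\big(\chi^*(n)H(\log n)+\overline{\chi^*}(n)H(-\log n)\big)$$
$$=\mathbf 1_{r=1}\int H(w)(e^{w/2}+e^{-w/2})\,dw+O\Big(\int|\widehat H(\tau)|\log(r(|\tau|+2))\,d\tau\Big).\tag{2.2}$$
Here $\frac12+i\gamma$ runs over the nontrivial zeros of $L(s,\chi^*)$. For $|t|\le T$, write
$$\mathcal N_\psi=\sum_\gamma\frac1{1+\ell^2(\gamma-t)^2},\qquad Y=1+\frac{\log T}{\log x}.$$

First take $H(w)=V(w)e^{-itw}/w$. The trivial estimate gives $\widehat H(\tau)\ll\log u$, and two integrations by parts give $\widehat H(\tau)\ll(\ell|\tau-t|)^{-2}$. The error term in (2.2) is therefore $O(jY\log u)$. Higher prime powers contribute $O(\log u)$, and only $O(j)$ primes above $e^\ell$ divide $qD$. Multiplying by $\alpha_\psi$ and summing, we obtain
$$|P_1|\le|Z_0|+C\log u\Big(jY+\sum_\psi|\alpha_\psi|\mathcal N_\psi\Big),\tag{2.3}$$
where $Z_0=\sum_{y<p\le e^{2\ell}}f(p)(1-V(\log p))\chi(p)p^{-s}$.

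Next take $H(w)=\ell^{-1}\max\{0,1-|w|/\ell\}^2e^{-itw}$. With $\xi=\ell(\tau-t)$, we have
$$\widehat H(\tau)=\frac{4(\xi-\sin\xi)}{\xi^3}\asymp\frac1{1+\xi^2}.$$
Higher prime powers now contribute $O(1)$, and primes dividing $qD$ contribute $O(j)$. The polar term is $O(e^{\ell/2}/(1+|t|))$.

Let $E_\psi$ be the set of $(t,\chi)$ with $\chi\psi$ principal and $|t|\le e^\ell$. On $E_\psi$ we use the classical bound $\mathcal N_\psi\ll\log(|t|+2)\ll\log x$. Elsewhere we use (2.2). Together these give
$$\mathcal N_\psi\ll jY+|Z_\psi|+\mathbf 1_{E_\psi}\log x,\qquad Z_\psi=\sum_{p\le e^\ell}\frac{\log p}\ell\Big(1-\frac{\log p}\ell\Big)^2\frac{\psi(p)\chi(p)}{p^s}.\tag{2.4}$$

Lemma 2.1 applies to $Z_0$ and to each $Z_\psi$, with $\sum_p|z_p|/p\ll\log u$. Since $|S_b|\ll M$, we also have
$$\mathbb E_T|S_b|\mathbf 1_{E_\psi}(\log x)^j\ll\frac{Me^\ell(\log x)^j}{T\varphi(q)}\ll1.$$
Insert (2.4) in (2.3), and apply Minkowski's inequality in $L^j$ with the weight $|S_b|$. The lemma follows from $\sum_\psi|\alpha_\psi|\le B$ and $(jY)^j\le e^jj!\,T^{j/\log x}$. ∎

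## 3. The LSD method on short progressions: A general estimate

Put $v_0=\exp(\frac12\sqrt{\log x})$, and let $f$ be as in §2.2. Let $\mathcal G\ge(\log x)^{-B}$ and $\mathcal B\le x^{1/100}$. We call $F:\mathbb N\to\mathbb C$ **admissible** with parameters $\mathcal G,\mathcal B$ if there is $F^*\ge0$ such that the following hold.

**(A1)** We have $|F|\le\tau_B$. Also $|F(mn)|\le F^*(m)\tau_B(n)$ whenever $n>1$ and $P^+(m)<P^-(n)$.

**(A2)** For $v_0\le v\le y$,
$$\sum_{P^+(m)\le v,\ (m,q)=1}F^*(m)\,m^{1/\log v-1}\le\mathcal G.$$

**(A3)** For each $1\le j\le J$ there is $\sigma_j$, supported on the $y$-smooth integers, with $|\sigma_j|\le\min\{\tau_B,B^jF^*\}$ and
$$F(mn)=\sigma_j(m)f(n)$$
whenever $m$ is $y$-smooth and $n$ is a product of $j$ distinct primes exceeding $y$.

**(A4)** We have $\sigma_j=\int b_\tau\,d\nu_j(\tau)$ for a complex measure $\nu_j$, where the $b_\tau$ are multiplicative, $|b_\tau|\le\tau_B$, and $\int\mathcal V(b_\tau)\,d|\nu_j|\le B^j\mathcal B$.

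**Proposition 3.1.** *Assume GRH, fix $\epsilon\in(0,1)$, and let $F$ be admissible. If $x^{9/20}q\le h\le h'\le x$, then*
$$\Delta_F(h,h')\ll_\epsilon\frac{h\mathcal G}{\varphi(q)\log x}\Big(e^{-u/200}+\mathbf 1_{h'\ne h}\frac{u^Ch'}{x\log x}\Big)+e^{\epsilon u}\mathcal B\sqrt x.$$

We use Shiu's theorem [18] in the following form. If $g$ is multiplicative with $0\le g\le\tau_C$, if $(b,q)=1$, and if $qX^{1/10}\le H\le X$, then
$$\sum_{\substack{X<n\le X+H\\ n\equiv b\ (q)}}g(n)\ll_C\frac H{\varphi(q)\log X}\exp\Big({\sum_{p\le X}}'\frac{g(p)}p\Big).\tag{3.1}$$

### 3.1. Discarding the exceptional integers

Let $I\subset(x,2x]$ be an interval with $N=|I|/q\ge x^{2/5}$. Put
$$\mathcal A=\{n\in I:n\equiv a\ (q)\},\qquad\mathcal T=\frac{|I|\,\mathcal G}{\varphi(q)\log x}.$$
For $m\le x^{1/10}$ and $2\le v\le x$, (3.1) gives
$$\sum_{n:\ mn\in\mathcal A,\ P^-(n)>v}\tau_{8B}(n)\ll\frac{|I|}{m\varphi(q)\log x}\Big(\frac{\log x}{\log v}\Big)^{8B}.\tag{3.2}$$
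We remove three subsets of $\mathcal A$.

**The set $\mathcal E_1$** consists of the $n$ that are divisible by $p^2$ for some $p>v_0$, or whose $v_0^2$-smooth part exceeds $\sqrt M$.

The primes $v_0<p\le x^{1/3}$ account for $O(N/v_0+x^{1/3})$ integers. If $n=bp^2$ with $p>x^{1/3}$, then $b\le2x^{1/3}$. Given $b$, the prime $p$ lies in an interval of length at most $|I|/\sqrt{xb}$, and in one of at most $2^{\omega(q)+1}$ classes modulo $q$. These primes therefore account for at most $x^{o(1)}(Nx^{-1/3}+x^{1/3})$ integers.

In the remaining case put $v=v_0^2$. Then $n$ has a $v$-smooth divisor $b\in(\sqrt M,v\sqrt M]$. By Rankin's trick, the number of such $n$ is
$$\ll N\sum_b\frac1b\ll N\exp\Big(-\frac{\sqrt{\log x}}{200}\Big)\log v.$$
The Cauchy–Schwarz inequality and (3.1) now give
$$\sum_{n\in\mathcal E_1}\tau_B(n)\ll N\exp\Big(-\frac{\sqrt{\log x}}{500}\Big)\ll e^{-u}\mathcal T.\tag{3.3}$$

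**The set $\mathcal E_2$** consists of the $n\notin\mathcal E_1$ whose $y$-smooth part exceeds $\sqrt M$.

Let $u_i=2^iu$ and $y_i=x^{1/u_i}$, and let $m_i$ be the $y_i$-smooth part of $n$. Take the least $i\ge1$ with $m_i\le\sqrt M$. Since $n\notin\mathcal E_1$, we have $y_i>v_0$, and $n/m_i$ is squarefree. The prime factors of $m_{i-1}/m_i$ are at most $y_i^2$, so
$$1<(m_{i-1}/\sqrt M)^{1/\log y_i}\le e^{-u_i/200}\,m_i^{1/\log y_i}\,8^{\omega(n/m_i)}.$$
Thus (A1), (3.2) and (A2) yield
$$\sum_{n\in\mathcal E_2}|F(n)|\ll\mathcal T\sum_{i\ge1}e^{-u_i/200}u_i^{8B}\ll e^{-u/200}\mathcal T.\tag{3.4}$$

**The set $\mathcal E_3$** consists of the remaining $n$ with more than $J$ prime factors above $y$.

Put $J_0=J/20$. Write $n=mbn'$, where $m$ is the $y$-smooth part and $b$ is the product of the $J_0$ least prime factors above $y$. Then $b\le(2x)^{1/20}$ and $|F(n)|\le F^*(m)B^{J_0}\tau_B(n')$. Applying (3.2) to the sum over $n'$, we obtain
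$$\sum_{n\in\mathcal E_3}|F(n)|\ll\mathcal Tu^{8B}\frac{(2B\log u)^{J_0}}{J_0!}\ll e^{-u/2}\mathcal T.\tag{3.5}$$

Applying (3.2) with $v=y$ to the integers outside these three sets, we also find that
$$\sum_{n\in\mathcal A}|F(n)|\ll u^C\mathcal T.\tag{3.6}$$

### 3.2. Factoring the Dirichlet series

From now on suppose that $x^{9/20}\le N\le x^{2/3}$. Let $S_j=\sum_m\sigma_j(m)\Phi(m)\chi(m)m^{-s}$. Define $F^\sharp$, on the integers coprime to $q$, by
$$\sum_n\frac{F^\sharp(n)\chi(n)}{n^s}=\sum_{j=1}^J\frac{S_jP^j}{j!}.$$
Let $n=mn'\le2x$, where $m$ is the $y$-smooth part, and suppose that $n'$ has $j$ prime factors counted with multiplicity. If $1\le j\le J$, then
$$F^\sharp(n)=\sigma_j(m)\Phi(m)\prod_{p^l\parallel n'}\frac{f(p)^l}{l!},$$
and otherwise $F^\sharp(n)=0$. Hence $|F^\sharp|\le\tau_B$ on $\mathcal A$, and $|F^\sharp|\le|F|$ outside $\mathcal E_1$. Outside all three exceptional sets we have $F^\sharp=F$.

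Let $w$ be the continuous trapezoid that vanishes outside $I$ and equals $1$ except on two end pieces of length $e^{-u}|I|$. By (3.3)–(3.5), and by (3.6) applied to the end pieces,
$$\sum_{n\in\mathcal A}F(n)=\frac1{\varphi(q)}\sum_\chi\overline\chi(a)\sum_nF^\sharp(n)\chi(n)w(n)+O(e^{-u/200}\mathcal T).\tag{3.7}$$
Using the decomposition of §2.2 that belongs to $j$, we write
$$\frac{S_jP^j}{j!}=\frac{S_jP_1^j}{j!}+P_0E_j,\qquad E_j=\frac{S_j}{j!}\sum_{i=0}^{j-1}P^iP_1^{j-1-i}.\tag{3.8}$$
Each function here has the form $\int v^{-s}\,d\mathfrak m(v)$, for a compactly supported complex measure $\mathfrak m$ on $(0,\infty)$. We identify the function with its measure. Products correspond to multiplicative convolutions, and the norm $\|\mathfrak m\|=\int v^{-1}\,d|\mathfrak m|$ is submultiplicative. The inner sum in (3.7) is the integral of $w$ against the measures in (3.8), summed over $j$.

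### 3.3. The main term

We have $\|S_j\|\le B^j\mathcal G$ and $\|P\|+\|P_0\|\ll\log u$. Hence
$$\sum_j\|E_j\|\ll\mathcal G\sum_j\frac{(C\log u)^{j-1}}{(j-1)!}\ll u^C\mathcal G.$$
The measure $P_0E_j$ has density
$$v\longmapsto\beta_\chi\int\frac{V(\log(v/c))}{\log(v/c)}\,\frac{dE_j(c)}c.$$
The function $t\mapsto V(t)/t$ is $O(1/\ell)$, and has Lipschitz constant $O(1/\ell^2)$.

Multiply these densities by $\overline\chi(a)$, sum over $j$ and $\chi$, and call the result $\rho_a$. By the properties of $\beta_\chi$, it depends on $a$ only through $a\bmod d$. It does not depend on $I$. For $v,v'\in[x,2x]$,
$$\rho_a(v)\ll\frac{u^C\mathcal G}{\log x},\qquad\rho_a(v)-\rho_a(v')\ll\frac{u^C\mathcal G\,|v-v'|}{x(\log x)^2}.\tag{3.9}$$
The terms $P_0E_j$ therefore contribute $\varphi(q)^{-1}\int_I\rho_a+O(u^Ce^{-u}\mathcal T)$ to (3.7).

### 3.4. The error term

Put $T_0=x/|I|$, so that $T_0\ge1$ and $qT_0\ge x^{1/3}$. By partial integration, the Mellin transform of $w$ satisfies
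$$\widetilde w(\tfrac12+it)\ll\sqrt x\,\min\{T_0^{-1},\ |t|^{-1},\ e^uT_0t^{-2}\}.$$
By Mellin inversion on the critical line, the terms $S_jP_1^j/j!$ contribute
$$\ll\sqrt x\sum_{j\le J}\ \sum_{T=2^iT_0,\ i\ge0}\min\Big\{1,\frac{e^uT_0}T\Big\}\frac{\mathbb E_T|S_j||P_1|^j}{j!}.$$
Since $e^uT_0\le x$, we have $\sum_T\min\{1,e^uT_0/T\}\,T^{j/\log x}\ll ue^j$. By (A4) and Lemma 2.2, the contribution is therefore
$$\ll u^C(C\log u)^J\,\mathcal B\sqrt x\ll_\epsilon e^{\epsilon u}\mathcal B\sqrt x,$$
because $J\ll u/\log u$. We have proved that
$$\sum_{n\in\mathcal A}F(n)=\frac1{\varphi(q)}\int_I\rho_a+O\big(e^{-u/200}\mathcal T+e^{\epsilon u}\mathcal B\sqrt x\big).\tag{3.10}$$

Finally, let $h_1=\min\{h,qx^{3/5}\}$. Divide $(x,x+h]$ and $(x,x+h']$ into intervals with lengths in $[h_1,2h_1]$. Divide the second sum in $\Delta_F$ into its $\varphi(q)/\varphi(d)$ reduced classes modulo $q$; they all have the same density $\rho_a$. Apply (3.10) to each piece.

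The main terms cancel when $h=h'$, and otherwise their difference is bounded by (3.9). The last error term in (3.10) contributes $O((h/h_1)e^{\epsilon u}\mathcal B\sqrt x)$ in total. If $h_1<h$, this is $O(hx^{-1/20}/q)$, which is absorbed by the first term of the proposition. This proves Proposition 3.1. ∎

## 4. Multiplicative functions: Proofs of Theorems 1.1 and 1.2 and their corollaries

In this section we take $B=A$ and $F^*=|f|$. By the Euler product, (A2) holds with $\mathcal G\asymp\mathcal M\log x$, and $1\ll\mathcal G\ll(\log x)^A$.

### 4.1. Proof of Theorem 1.2

Take $F=f$, and let every $\sigma_j$ be the restriction of $f$ to the $y$-smooth integers. Then $F$ is admissible with $\mathcal B=\exp(\sum'_{p\le x}|f(p)|^2/(4p))$. Apply Proposition 3.1 with $u=200(K+A)\log\log x$, taking its parameter $\epsilon$ sufficiently small. If $h'\ne h$, then $h'=x^{9/10}$, so the term involving $h'$ is negligible. ∎

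### 4.2. Proof of Theorem 1.1

For $W<u_0$ the result follows from (3.1). Otherwise take $u=W$. Define
$$\xi_p=\tfrac12\log(2/|f(p)|)\qquad\text{if }p\le y\text{ and }f(p)\ne0,$$
and $\xi_p=0$ for all other primes. Put
$$\xi(n)=\sum_{p\parallel n}\xi_p,\qquad\Xi={\sum_p}'\frac{|f(p)|\xi_p}p.$$
Let $\varrho(v)$ vanish for $v\le-1$, equal $1$ for $v\ge0$, and be linear in between. Set
$$F(n)=f(n)\,\varrho\big(\xi(n)-\Xi+W/2\big).$$

**The atypical integers.** For $0\le\kappa\le1$, we have
$$|f(n)-F(n)|\le|f(n)|\,e^{\kappa(\Xi-W/2-\xi(n))}.$$
The function $|f|e^{-\kappa\xi}$ is multiplicative and is at most $\tau_{A^2}$. So (3.1) gives
$$\Delta_{f-F}(h,x)\ll\frac{h\mathcal M}{\varphi(q)}\exp\Big(-\frac{\kappa W}2+{\sum_p}'\frac{|f(p)|(e^{-\kappa\xi_p}-1+\kappa\xi_p)}p\Big).$$
The numbers $\xi_p$ are bounded below, so $e^{-\kappa\xi_p}-1+\kappa\xi_p\ll\kappa^2\xi_p^2$. Also $v\log^2(2/v)\ll Q(v/2)$ for $0<v\le A$. Indeed, the left side is bounded, both sides have a double zero at $v=2$, and the right side has no other zero in $[0,A]$.

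The exponent is thus at most $-\kappa W/2+C\kappa^2\Theta$ for some $C\ge1$. With $\kappa=W/(4C(\Theta+W))$, it is at most $-W^2/(16C(\Theta+W))$.

**The typical integers.** Conditions (A1) and (A3) hold, with $\sigma_j$ the restriction of $F$ to the $y$-smooth integers. The Fourier transform of $e^{-v}\varrho(v)$ is integrable. Hence $\varrho(v)=\int e^{(1+i\tau)v}\,d\nu(\tau)$ for a fixed finite measure $\nu$.

This gives (A4), with $b_\tau$ the restriction of $fe^{(1+i\tau)\xi}$ to the $y$-smooth integers. For $p\le y$ we have $|b_\tau(p)|^2=2|f(p)|\le A^2$, and $|b_\tau(p^l)|=|f(p^l)|$ for $l\ge2$. We may therefore take
$$\mathcal B\ll\exp\Big(\frac W2+{\sum_{p\le y}}'\frac{|f(p)|/2-|f(p)|\xi_p}p\Big).$$
The numerator in the sum equals $Q(|f(p)|/2)+|f(p)|-1$. Extending the sum to $p\le x$ and using Mertens' theorem, we get
$$\mathcal B\ll u^Ce^{\Theta+W/2}\,\mathcal M\,\frac q{\varphi(q)}.$$
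By the hypothesis on $h$, it follows that $e^{u/8}\mathcal B\sqrt x\ll e^{-W/4}h\mathcal M/\varphi(q)$. Proposition 3.1 now gives $\Delta_F(h,x)\ll e^{-W/200}h\mathcal M/\varphi(q)$. Adding the two estimates proves the theorem. ∎

### 4.3. Proofs of Corollaries 1.4 and 1.5

We may assume that $\epsilon<1$. In each case of Corollary 1.4, we have $\Theta=\kappa\log\log x+O(1)$. By the classical LSD method, the averages of $f$ over $[1,x]$ and $(x,2x]$ are asymptotically equal and have order $\mathcal M$. Apply Theorem 1.1 with $q=1$ and $W=\frac\epsilon2\log\log x$.

In Corollary 1.5 we have $D=1$. Under RH the long sums are $O(x^{1/2+o(1)})$, uniformly for $q\le x$, and so they are negligible. For $\mu$ and $\lambda$ we have $\mathcal M\asymp\varphi(q)/q$ and $\Theta\le\theta\log\log x+O(1)$. Parts 1 and 2 thus follow from Theorems 1.1 and 1.2. For $f=\lambda\tau_2$ we have $\Theta=0$, and part 3 follows on letting $W\to\infty$ slowly. ∎

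## 5. The Sathe–Selberg theorem in Cramér's range: Proof of Theorem 1.3

Write $L=L_q$. Since $q\le x$, we have $L\sim\log\log x$, so $k\le2AL$. Choose $B$ large in terms of $A$. Take $f=1$, $D=1$ and
$$F(n)=\mathbf 1_{\omega(n)=k},\qquad F^*(m)=B^{\omega(m)-k}\,\mathbf 1_{\omega(m)<k}.$$
Condition (A1) holds because $\tau_B(n)\ge B^{\omega(n)}$. The sum in (A2) is at most
$$\sum_{i<k}B^{i-k}\frac{(L+O(1))^i}{i!}\ll\frac{L^{k-1}}{(k-1)!},$$
since each term is at most half the next. We may thus take $\mathcal G\asymp\delta(k)\log x$, and this exceeds $(\log x)^{-B}$.

Put $r=\sqrt{2k/L}\le B$. On the $y$-smooth integers, define
$$\sigma_j(m)=\mathbf 1_{\omega(m)=k-j}=\frac1{2\pi}\int_0^{2\pi}(re^{i\tau})^{\omega(m)+j-k}\,d\tau.$$
Then (A3) and (A4) hold with $\mathcal B=r^{1-k}e^{r^2L/4}\le(\log x)^{O(1)}$. By Stirling's formula,
$$\mathcal B=\Big(\frac L{2k}\Big)^{(k-1)/2}e^{k/2}\asymp L^{(k-1)/2}\,\frac{\Gamma((k+1)/2)}{\Gamma(k)}=\frac{\delta(k)}{\delta((k+1)/2)}.$$
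The hypothesis on $h$ therefore gives $\mathcal B\sqrt x\ll h\delta(k)/(R\varphi(q))$. It also gives $h/q\gg\sqrt x$, because $\delta(v)\le e^L/\log x\ll\varphi(q)/q$ for all $v\ge1$. Proposition 3.1, with $u=\max\{u_0,\log R\}$, now yields
$$\Delta_F(h,x)\ll R^{-1/200}\,\frac{h\,\delta(k)}{\varphi(q)}.$$

It remains to bound the long sum from below. Let $p_0$ be a large constant and $v=x^{1/(24A)}$. Choose $k-1$ primes independently from $\{p_0<p\le v:p\nmid q\}$, with probabilities proportional to $1/p$. The total weight of this set is $L'=L-O(1)$.

The probability of a repetition is at most $k^2L'^{-2}\sum_{p>p_0}p^{-2}\le1/4$. The expected logarithm of the product is at most $3A\log v$, so the product exceeds $\sqrt x$ with probability at most $1/4$. Hence
$$\sum_m\frac1m\ge\frac{L'^{\,k-1}}{2(k-1)!}\gg\frac{L^{k-1}}{(k-1)!},\tag{5.1}$$
where $m\le\sqrt x$ runs over the squarefree $v$-smooth integers coprime to $q$ with $\omega(m)=k-1$.

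For each such $m$, there are $\gg x/(m\log x)$ primes $p\nmid q$ in $(x/m,2x/m]$. The products $mp$ are distinct and have $k$ prime factors. The long sum is thus $\gg x\delta(k)$, which proves the theorem. ∎

## 6. Optimality of the exponent: Proof of Theorem 1.6

Here $q=D=1$, so the preceding results need only RH. Write $E(s)=\sum_pe_x(p)p^{-s}$. An integer $n\le2x$ has at most one prime factor in the support of $e_x$, even with multiplicity. Hence
$$\sum_{x<n\le x+h}(\lambda_x(n)-\lambda(n))=\sum_{x<mp\le x+h}\lambda(m)e_x(p),\tag{6.1}$$
and only $m\le\sqrt M$ occur on the right.

### 6.1. The case $\kappa>\theta$

By Corollary 1.5, it suffices to bound (6.1). Fix a small $\epsilon>0$, and put $L=\log\log x$. By the Brun–Titchmarsh inequality and Rankin's trick, the terms with $\omega(m)<(1-\epsilon)L$ contribute $O(h(\log x)^{-Q(1-\epsilon)})$.

For the other terms, let
$$S(s)=\sum_{\omega(m)\ge(1-\epsilon)L}\lambda(m)\Phi(m)m^{-s}.$$
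Detect each value of $\omega(m)$ by Cauchy's formula on $|z|=\sqrt2$, and apply Lemma 2.1 to $b=\lambda z^\omega$. This gives
$$\mathbb E_T|S|\ll(\log x)^{1/2}\sum_{i\ge(1-\epsilon)L}2^{-i/2}\ll(\log x)^{\theta+\epsilon}.$$
Also $\mathbb E_T|S|^2\ll\log x$, by (2.1). For $x/h\le T\le x^{2/3}$ and large fixed $k$, Hölder's inequality gives
$$\mathbb E_T|SE|\le(\mathbb E_T|S|)^{1-2/k}(\mathbb E_T|S|^2)^{1/k}(\mathbb E_T|E|^k)^{1/k}\ll(\log x)^{\theta+2\epsilon}.$$

Replace the interval by a smooth weight with end pieces of length $h/\log x$. This costs $O(h/\log x)$. The Mellin transform of the weight decays rapidly for $|t|>(x/h)\log x$, so the range $|t|>x^{2/3}$ is negligible by trivial estimates. As in §3.4, the remaining range contributes $O(\sqrt x(\log x)^{\theta+3\epsilon})$. Choosing $3\epsilon<\kappa-\theta$ proves part 1.

### 6.2. The case $\kappa<\theta$

Let $X$ be large, and put
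$$L=\log\log X,\qquad K=\lfloor L\rfloor,\qquad v=X^{1/L^3},\qquad\eta=\tfrac12X^{-1/2}(\log X)^\kappa.$$
Let $\mathcal R$ be the set of fractions $r=m/m'$ such that $mm'$ is squarefree and $v$-smooth, $\omega(m)-\omega(m')=K$, and $\omega(mm')\le L^2$. Then $mm'\le X^{1/L}$, so $|\mathcal R|\le X^{o(1)}$. Define
$$c(r)=\frac{\lambda(m)\,2^{-\omega(m')}}{m'},\qquad g(t)=\sum_{r\in\mathcal R}c(r)\,r^{-1/2+it}.$$

**Moments of $g$.** We claim that for fixed $k\in\mathbb N$ and $T\ge X^{1/3}$,
$$\Big(\frac1T\int_{-T}^T|g(t)|^{2k}\,dt\Big)^{1/(2k)}\ll_k2^{K/2}(\log X)^{1/2}\le(\log X)^{1-\theta}.\tag{6.2}$$
The distinct frequencies of $g^k$ are separated by at least $X^{-o(1)}$. By the mean value theorem for well-spaced frequencies [2], we may replace the $p^{it}$ by independent random variables $\zeta_p$, uniform on the unit circle. For $|z|=1$, consider
$$\Pi(z,w)=\prod_{p\le v}\Big(1+w\,\frac{\overline{z\zeta_p}-z\zeta_p}{\sqrt{2p}}\Big).$$
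We obtain $2^{-K/2}g$ by keeping the terms of degree at most $L^2$ in $w$, setting $w=1$, and extracting the coefficient of $z^K$.

When $w=1$, the squared modulus of the factor at $p$ is $1+2(\operatorname{Im}z\zeta_p)^2/p$. Its $k$-th power has mean $1+k/p+O_k(p^{-2})$. Thus $\|\Pi(z,1)\|_{2k}\ll_k(\log v)^{1/2}$.

For $|w|=2$, the same norm is at most $(\log v)^{O_k(1)}$. By Cauchy's formula, the discarded terms have norm at most $2^{-L^2}(\log v)^{O_k(1)}=o(1)$. Extracting the coefficient of $z^K$ is an average over $z$, so (6.2) follows.

**The choice of $x$.** Let $\vartheta$ be Chebyshev's function. Under RH, the estimate of Selberg [17], in the form given by Saffari and Vaughan [16], states that
$$\int_Y^{2Y}|\vartheta(t+\beta t)-\vartheta(t)-\beta t|^2\,dt\ll\beta Y^2\log^2(2/\beta)\qquad(0<\beta\le1).$$
By averaging, we may therefore choose $x\in[X,2X]$ such that
$$\sum_{r\in\mathcal R}\int_0^1\Big|\vartheta\Big(\frac{x(1+\eta\xi)}r\Big)-\vartheta\Big(\frac xr\Big)-\frac{x\eta\xi}r\Big|\,d\xi\le X^{1/4+o(1)}.\tag{6.3}$$
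Note that $h\ll x\eta\le h$.

**The perturbation.** Fix a smooth function $\Psi:\mathbb R\to[0,1]$, supported in $[0,1]$ and not identically zero. Put
$$e_x(p)=\pm\frac{\log p}{2\log X}\sum_{r\in\mathcal R}c(r)\,\Psi\Big(\frac{pr/x-1}\eta\Big),$$
with one sign for all $p$, to be chosen below. The summands have disjoint supports, on which $p=X^{1+o(1)}$. Hence $|e_x(p)|\le1$.

For $|t|\le x^{2/3}$, partial summation and (6.3) give
$$E(\tfrac12+it)=\pm\frac{\eta\,x^{1/2-it}g(t)}{2\log X}\int_0^1\frac{\Psi(\xi)\,d\xi}{(1+\eta\xi)^{1/2+it}}+O\big(X^{-1/4+o(1)}(1+\eta|t|)\big).$$
Thus $E(\frac12+it)\ll(\log X)^{\kappa-1}|g(t)|+X^{-1/13}$. By (6.2) and the assumption $\kappa<\theta$, this is a small perturbation.

**The resulting bias.** Suppose that $p$ lies in the support of the summand belonging to $r=m/m'$, and that $x<m_1p\le x+h$. Then $|m_1m'-m|\ll m\eta=o(1)$, so $r=m_1$. Conversely, if $r=m$ is an integer, then every prime in that support has $x<mp\le x+h$, and $\lambda(m)c(m)=1$.

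By (6.3), the sum in (6.1) therefore equals
$$\pm\frac{x\eta}{2\log X}\Big(\int_0^1\Psi\Big)\sum_{\substack{P^+(m)\le v\\ \omega(m)=K}}\frac{\mu^2(m)}m+O(X^{1/4+o(1)}).$$
The estimate for repetitions used in (5.1) shows that the sum over $m$ is
$$\gg\frac{(L-3\log L-O(1))^K}{K!}\asymp\frac{\log X}{L^{7/2}}.$$
So (6.1) has modulus $\gg hL^{-7/2}$. For one of the two choices of sign, $\sum_{x<n\le x+h}\lambda_x(n)$ is at least as large in modulus. This proves part 2. ∎
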